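\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathtools,fullpage,hyperref}

\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{rem}[equation]{Remark}
\newtheorem{ex}[equation]{Example}
\theoremstyle{plain}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{thmalpha}{Theorem}
\renewcommand{\thethmalpha}{\Alph{thmalpha}}

\newcommand{\fA}{\mathfrak A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\III}{\mathrm{III}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Cone algebras and entanglement spectra of quantum Hall states}
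\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The type of the von Neumann algebra of a cone describes the entanglement of a lattice state at large scales. It can vary within a gapped phase, and van Luijk, Stottmeister and Wilming conjectured that some topological phases nevertheless force the most entangled type, $\III_1$, on all of their members. We show that every charge-conserving phase with nonzero Hall conductance does so. The proof finds a chiral, linearly dispersing mode in the entanglement Hamiltonian of an arbitrary interacting quantum Hall state, as predicted by Li and Haldane. We also show that any entangled state can be embezzled between a large finite region and its complement. We assume neither translation invariance, nor Haag duality, nor an area law.
\end{abstract}
\maketitle

\section{Introduction}

A quantum Hall state is a gapped ground state of a two-dimensional system with a conserved charge and a nonzero Hall conductance. A physical edge of such a system carries a gapless chiral current \cite{Wen}. Li and Haldane \cite{LH} proposed that this mode can also be seen without a physical edge, in the spectrum of the reduced density matrix of a region. The correspondence is well understood for free fermions \cite{Fid,TZV}. For interacting systems it rests on numerical and field-theoretic arguments \cite{QKL,SS}, and the lowest part of the entanglement spectrum is known not to be universal \cite{CKS}. More recently, Fan, Sahay and Vishwanath \cite{FSV} gave a formula for the Hall conductance in terms of modular flow, which was used in \cite{LLMS} to set chirality against a strict area law. We know of no theorem that derives a chiral mode in the entanglement Hamiltonian of an interacting system from the spectral gap alone.

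In the thermodynamic limit, a region $\Lambda$ is described by a factor $\cR_\Lambda$, the weak closure of its observables in the ground state representation. The type of $\cR_\Lambda$ records how $\Lambda$ is entangled with the rest of the plane. The extreme case is type $\III_1$. These are exactly the factors for which every state is \emph{embezzling}: any finite-dimensional entangled state can be extracted from it by local unitaries, with an arbitrarily small disturbance \cite{vDH,vLSWW}.

The type has been computed in several solvable models. Naaijkens \cite{Naa11} showed that the cone algebras of the toric code are infinite factors that are not of type I, and Ogata \cite{Oga} showed that they are of type $\mathrm{II}_\infty$. Wallick \cite{Wal} obtained the same result for cones along a gapped boundary. Type III factors occur in Levin--Wen models \cite{JNPW}. These results concern particular wave functions. For a whole phase, the general constraint we know of is that anyons exclude type I \cite{NO}. In fact the type is not a phase invariant: van Luijk, Stottmeister and Wilming \cite{vLSW} showed that every gapped phase in two dimensions, even the trivial one, has members of type $\III_1$. They conjectured that, conversely, there are topological phases in which \emph{every} member is of this type.

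We prove that quantum Hall phases have this property. In the following statements, $\omega$ is a gapped ground state of a finite-range, charge-conserving Hamiltonian of spins or fermions on $\bbZ^2$, and $\sigma$ is its Hall conductance. More generally, $\omega$ may be any admissible state (Definition \ref{def:admissible}). A region has an \emph{edge of length $L$} if it looks like a half-plane in some disc of radius $10L$ (Definition \ref{def:edge}).

\begin{thmalpha}\label{thm:A}
Suppose $\sigma\neq0$. If $\Lambda$ is a cone, a half-plane, or any region with arbitrarily long edges, then $\cR_\Lambda$ is the hyperfinite factor of type $\III_1$.
\end{thmalpha}

Since $\sigma$ is constant on charge-conserving phases \cite{KS}, this applies to every member of every integer or fractional quantum Hall phase. The mechanism is a sum rule for the entanglement Hamiltonian. For a smooth function $\varphi\colon\bbR\to\bbC$ supported in $[-1,1]$, put
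\[
\kappa(\varphi)\coloneqq-i\int\overline{\varphi}\,\varphi' .
\]
This is a real number. If $\varphi(t)=e^{ikt}\psi(t)$ with $\psi$ real, then $\kappa(\varphi)=k\int\psi^2$.

\begin{thmalpha}\label{thm:B}
Let $\Lambda$ be a finite or infinite region with an edge of length $L$. Let $Z$ be the charge density wave along this edge with profile $\varphi(\cdot/L)$, defined in \eqref{eq:Z}. Let $\nu_Z$ be the distribution of the entanglement energy $E$ that it transfers (Definition \ref{def:nu}). Then
\[
\nu_Z(\bbR)\le CL,\qquad
\int\tanh^2\!\tfrac E2\,d\nu_Z\le\frac CL,\qquad
\Bigl|\int\tanh\tfrac E2\,d\nu_Z-\sigma\kappa(\varphi)\Bigr|\le\frac CL .
\]
If $\sigma\kappa(\varphi)>0$, there are $a,b,c>0$, independent of $\Lambda$ and $L$, such that $\nu_Z([a/L,b/L])\ge cL$ for all large $L$. If $\sigma\kappa(\varphi)<0$, the same holds for $[-b/L,-a/L]$.
\end{thmalpha}

Thus a wave with wave number $k/L$ has a fixed fraction of its weight at energies of order $1/L$ with the sign of $\sigma k$. For finite regions we obtain an operational form of Theorem \ref{thm:A}.

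\begin{thmalpha}\label{thm:C}
Suppose $\sigma\ne0$. Let $\Lambda$ be a finite region with an edge of length $N$, and let $\rho$ be its reduced density matrix.
\begin{enumerate}
\item For all $t\neq0$, we have $|\Tr\rho^{1+it}|\le C(|t|^{-1}+t^2)N^{-1/11}$.
\item Let $\Xi\in\bbC^d\otimes\bbC^d$ be a unit vector with entanglement entropy $S$, and let $\Omega$ be the GNS vector of $\omega$. There are charge-conserving unitaries $W\in\cR_\Lambda\otimes M_d$ and $W'\in\cR_{\Lambda^c}\otimes M_d$, acting on the first and second copy of $\bbC^d$ respectively, such that
\[
\bigl\|WW'(\Omega\otimes|00\rangle)-\Omega\otimes\Xi\bigr\|\le C\bigl(SN^{-1/11}\bigr)^{1/6}.
\]
\end{enumerate}
The constant $C$ does not depend on $\Lambda$, $N$, $t$, $d$ or $\Xi$.
\end{thmalpha}

Our argument has parallels in the treatment of the toric code with boundary in \cite{Wal}, which builds on \cite{Naa11,Naa12,KMSW}. Two steps of that work are relevant. In the proof of Haag duality, a string operator whose excitations lie on the boundary of a cone is paired with an operator in the complement that has the same effect on the ground state. In the study of the type, a noncommuting pair of string operators is moved to infinity along the boundary, where all normal states agree. We apply two similar steps to the same operators, with slowly varying charge density waves in place of strings. The pairing now has an error of order $L^{-1/2}$, while the commutator stays of order one and is given by the Hall conductance. These two facts are compatible only if the modular spectrum has no gap above zero.

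Two limitations should be stated. Our phases are defined with charge conservation, as is usual for quantum Hall systems. We do not settle the version of the conjecture in \cite{vLSW} that allows arbitrary symmetry-breaking deformations. Also, Theorem \ref{thm:B} concerns the part of the entanglement spectrum that carries the weight of the state. It says nothing about the counting of the lowest levels in \cite{LH}.

The paper is arranged as follows. In \S\ref{sec:modular} we recall some modular theory and prove an inequality for operators with an approximate partner in the commutant. We describe the lattice systems in \S\ref{sec:systems} and their Hall conductance in \S\ref{sec:hall}. The edge operators are constructed in \S\ref{sec:edge}. Theorems \ref{thm:B}, \ref{thm:A} and \ref{thm:C} are then proved in \S\ref{sec:spectrum}, \S\ref{sec:cones} and \S\ref{sec:finite} respectively.

\section{A brief overview of modular theory}\label{sec:modular}

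A general reference for this section is \cite{Tak}. Inner products are linear in the second variable. Let $\cM$ be a von Neumann algebra on a Hilbert space $\cK$, and let $\Psi\in\cK$ be a unit vector. Let $P\in\cM$ be the projection onto $\overline{\cM'\Psi}$, and let $P'\in\cM'$ be the projection onto $\overline{\cM\Psi}$. On $PP'\cK$, the algebras $P\cM P$ and $P'\cM'P'$ are each other's commutants, and $\Psi$ is cyclic and separating for them. We write $\Delta$ and $J$ for the modular operator and modular conjugation. For $Z\in\cM$ and $Z'\in\cM'$ we have
\begin{equation}\label{eq:tomita}
PZ^*\Psi=J\Delta^{1/2}PZ\Psi,\qquad P'Z'^*\Psi=J\Delta^{-1/2}P'Z'\Psi .
\end{equation}
Up to unitary equivalence, $\Delta$ depends only on the state that $\Psi$ induces on $\cM$. We call it the modular operator of that state.

\begin{defn}\label{def:nu}
For $Z\in\cM$, let $\mu_Z$ be the spectral measure of $-\log\Delta$ in the vector $PZ\Psi$. We define the finite measure $\nu_Z$ on $\bbR$ by $d\nu_Z(E)\coloneqq(1+e^{-E})\,d\mu_Z(E)$.
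\end{defn}

\begin{ex}\label{ex:matrix}
Let $\cM$ be a matrix algebra, and let the state have density matrix $\sum_a\lambda_a|e_a\rangle\langle e_a|$ with all $\lambda_a>0$ and orthonormal $e_a$. The \emph{entanglement energies} are $\varepsilon_a\coloneqq-\log\lambda_a$. Writing $Z_{ba}\coloneqq\langle e_b,Ze_a\rangle$, we have
\[
\nu_Z=\sum_{a,b}(\lambda_a+\lambda_b)\,|Z_{ba}|^2\,\delta_{\varepsilon_b-\varepsilon_a}.
\]
\end{ex}

We will identify the type by means of the following part of Connes' classification.

\begin{thm}[{\cite[\S\S4--5]{Con}, \cite[Ch.~XII]{Tak}}]\label{thm:connes}
A factor with separable predual that is not of type $\III_1$ has a normal state, not necessarily faithful, whose modular operator has $1$ as an isolated point of its spectrum.
\end{thm}

For a semifinite factor, one takes the trace on a finite corner. For type $\III_\lambda$ with $0<\lambda<1$, one takes a periodic state, and for type $\III_0$ a lacunary one.

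The next lemma concerns an approximate analogue of the exact pairing of string operators in \cite{Naa12,Wal}.

\begin{lem}\label{lem:mirror}
Suppose $Z\in\cM$ and $Z'\in\cM'$ satisfy $\|(Z+Z')\Psi\|\le\eta$ and $\|(Z+Z')^*\Psi\|\le\eta$. Then $\|(1-P)Z\Psi\|\le\eta$ and $\|(1-P)Z^*\Psi\|\le\eta$. Moreover, $\nu_Z(\bbR)\le\|Z\Psi\|^2+\|Z^*\Psi\|^2$, and
\[
\int\tanh^2\!\tfrac E2\,d\nu_Z\le2\eta^2,\qquad
\Bigl|\int\tanh\tfrac E2\,d\nu_Z-\langle\Psi,[Z^*,Z]\Psi\rangle\Bigr|\le\eta^2 .
\]
\end{lem}

\begin{proof}
Since $Z'\Psi\in P\cK$, we have $(1-P)Z\Psi=(1-P)(Z+Z')\Psi$, and likewise for the adjoints. This gives the first two bounds. Put $\xi\coloneqq PZ\Psi$ and $\xi'\coloneqq-P'Z'\Psi$. By \eqref{eq:tomita},
\[
\nu_Z(\bbR)=\|PZ\Psi\|^2+\|PZ^*\Psi\|^2,\qquad
\int\tanh\tfrac E2\,d\nu_Z=\|PZ\Psi\|^2-\|PZ^*\Psi\|^2 .
\]
Removing $P$ increases each squared norm by an amount between $0$ and $\eta^2$. This proves the bound on the mass and the last inequality.

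Now apply $PP'$ to $(Z+Z')\Psi$ and to $(Z+Z')^*\Psi$. Using \eqref{eq:tomita} again, we find
\[
\|\xi-\xi'\|\le\eta,\qquad\|\Delta^{1/2}\xi-\Delta^{-1/2}\xi'\|\le\eta .
\]
We have the identity
\[
\frac{1-\Delta}{\sqrt{1+\Delta}}\,\xi
=\frac1{\sqrt{1+\Delta}}(\xi-\xi')-\frac{\Delta^{1/2}}{\sqrt{1+\Delta}}\bigl(\Delta^{1/2}\xi-\Delta^{-1/2}\xi'\bigr).
\]
The two bounded functions of $\Delta$ on the right have squares summing to $1$, so the right side has norm at most $\sqrt2\,\eta$. The squared norm of the left side is $\int\tanh^2(E/2)\,d\nu_Z$.
\end{proof}

\section{Lattice systems with a conserved charge}\label{sec:systems}

Let $\fA$ be the quasi-local algebra of a system on $\bbZ^2$ with either a spin of bounded dimension or a bounded number of fermionic modes at each site. For $X\subseteq\bbZ^2$, let $\fA(X)$ be the subalgebra of operators supported in $X$. In the spin case every operator counts as even. In both cases, even elements of $\fA(X)$ commute with $\fA(X^c)$. Let $\tr$ be the tracial state, and let $\Pi_X\colon\fA\to\fA(X)$ be the $\tr$-preserving conditional expectation. We have $\Pi_X\Pi_Y=\Pi_{X\cap Y}$ and $\Pi_\emptyset=\tr$; see \cite{AM} for the fermionic case. We write $B_r(x)$ for the set of sites within Euclidean distance $r$ of $x$.

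Each site has a self-adjoint \emph{charge} $q_x\in\fA(\{x\})$ with integer spectrum, and $\sup_x\|q_x\|<\infty$. For fermions, $q_x$ is the particle number. We write $[Q_X,A]\coloneqq\sum_{x\in X}[q_x,A]$ and $Q\coloneqq Q_{\bbZ^2}$. The derivation $i[Q,\cdot]$ generates the gauge action of $U(1)$, which commutes with every $\Pi_X$. Gauge-invariant operators are called \emph{neutral}. They are even.

Throughout, $C$ is a constant and $f$ is a bounded nonincreasing function that decays faster than every power. Both may change from line to line. They may depend on the state, and later on a width $w$ and on the profile $\varphi$, but never on the region or on the length, position or direction of an edge. A quantity bounded by both $f(r)$ and $f(r')$ is bounded by their geometric mean, and hence by $f(r)f(r')$ for a new $f$. We use this without comment.

A family $(b_x)_{x\in\bbZ^2}$ of even operators is \emph{almost local} if
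\[
\|b_x\|\le C,\qquad\|b_x-\Pi_{B_r(x)}b_x\|\le f(r)
\]
for all $x$ and $r$. If $(b_x)$ is almost local, so is $(\Pi_Xb_x)$, uniformly in $X$.

Given a state $\omega$, we let $(\pi,\cH,\Omega)$ be its GNS representation. Since $\fA$ is simple, we identify $\fA$ with $\pi(\fA)$. We put $\cR_X\coloneqq\fA(X)''$.

\begin{defn}\label{def:admissible}
A pure state $\omega$ is \emph{admissible} if it has the following two properties.
\begin{enumerate}
\item For finite sets $X,Y$ and even operators $A\in\fA(X)$, $B\in\fA(Y)$,
\[
|\omega(AB)-\omega(A)\omega(B)|\le\|A\|\,\|B\|\,|X|\,|Y|\,f(\dist(X,Y)).
\]
\item There are neutral self-adjoint operators $k_{xy}=-k_{yx}$ with
\[
\|k_{xy}\|\le f(|x-y|),\qquad\|k_{xy}-\Pi_{B_r(x)}k_{xy}\|\le f(r),
\]
such that $\Omega$ is an eigenvector of each \emph{dressed charge} $\bar q_x\coloneqq q_x-\sum_yk_{xy}$.
\end{enumerate}
\end{defn}

The family $(\bar q_x)$ is almost local, and $\omega([\bar q_x,A])=0$ for all $A\in\fA$. By (1), any almost local family satisfies
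\begin{equation}\label{eq:cluster}
|\omega(b_x^*b_y)-\omega(b_x^*)\omega(b_y)|\le f(|x-y|).
\end{equation}

Consider a Hamiltonian $\sum_xh_x$ whose terms are neutral, self-adjoint, uniformly bounded and of finite range. A \emph{gapped ground state} is a ground state whose GNS Hamiltonian $H$ has kernel $\bbC\Omega$ and no spectrum in $(0,\gamma)$ for some $\gamma>0$. We do not require it to be the only ground state, so systems with anyons are allowed. The next result is standard. The dressing goes back to \cite{HW}, and we use it in the form of \cite{BBDF,KS}.

\begin{prop}
Gapped ground states are admissible. Admissibility is preserved by stacking with a product of on-site charge eigenstates, and by evolution for a finite time under a time-dependent, almost local, neutral Hamiltonian.
\end{prop}

\begin{proof}
For a gapped ground state, the projection onto $\Omega$ is a spectral projection of $H$ and so lies in $\fA''$. Hence the state is pure. Property (1) is the exponential clustering theorem \cite{HK,NS}.

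For (2), let $\tau_t$ be the dynamics and put $j_{xy}\coloneqq i[h_y,q_x]-i[h_x,q_y]$. Since $h_x$ is neutral, $\frac d{dt}\tau_t(q_x)=\sum_y\tau_t(j_{xy})$. Choose a real Schwartz function $v$ with integral $1$ whose Fourier transform is supported in $(-\gamma,\gamma)$, and set
\[
k_{xy}\coloneqq-\int v(t)\int_0^t\tau_r(j_{xy})\,dr\,dt .
\]
The locality bounds follow from the Lieb--Robinson bound \cite{NS,NSY}. We have $\bar q_x=\int v(t)\tau_t(q_x)\,dt$, so the gap gives $\bar q_x\Omega=\omega(q_x)\Omega$.

The claim about stacking is immediate. Let $\alpha$ be an evolution as in the statement. By the Lieb--Robinson bound, $\alpha^{\pm1}$ preserves almost locality, and $\omega\circ\alpha$ satisfies (1). Integrating the continuity equation above for the generator of $\alpha^{-1}$ gives $\alpha^{-1}(q_x)=q_x+\sum_yl_{xy}$, where $l_{xy}$ is neutral, self-adjoint and antisymmetric and obeys the bounds in (2). Then $\alpha^{-1}(k_{xy})-l_{xy}$ verifies (2) for $\omega\circ\alpha$.
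\end{proof}

From now on we fix an admissible state $\omega$ and operators $k_{xy}$.

\begin{lem}\label{lem:factor}
The state $\omega$ is gauge invariant, and $\cR_\Lambda$ is a factor for every $\Lambda\subseteq\bbZ^2$.
\end{lem}

\begin{proof}
For local $A$, we have $\omega([Q,A])=\sum_{x,y}\omega([k_{xy},A])$. This sum converges absolutely and vanishes by antisymmetry. Hence $\omega$ is gauge invariant, and the gauge action extends to $\cR_\Lambda$.

An even central element of $\cR_\Lambda$ commutes with $\fA(\Lambda)$ and $\fA(\Lambda^c)$, so it is a scalar by purity. This settles the spin case. For fermions, it follows that the product of two odd central elements is a scalar, so the center has dimension at most two. The connected group $U(1)$ then acts trivially on the center. Since fermion parity is a gauge transformation, the center is even.
\end{proof}

\section{Hall conductance}\label{sec:hall}

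We need to know that the Hall conductance can be read off at any straight piece of boundary. This is known \cite{KS}, and we include the short proof in the form that we use. Define real numbers
\[
\mu_{zxy}\coloneqq i\omega([q_z,k_{xy}]).
\]
They satisfy $|\mu_{zxy}|\le f(\diam\{x,y,z\})$, and
\begin{equation}\label{eq:mu}
\mu_{zxy}=-\mu_{zyx},\qquad\sum_z\mu_{zxy}=0,\qquad\sum_y\mu_{zxy}=0 .
\end{equation}
The second identity holds because $k_{xy}$ is neutral. The third holds because $\sum_yk_{xy}=q_x-\bar q_x$ and $[q_z,q_x]=0$. For $U\subseteq\bbZ^2$, put
\[
m^U_{xy}\coloneqq\sum_{z\in U}\mu_{zxy}=i\omega([Q_U,k_{xy}]).
\]
This is a divergence-free current, in the sense that $\sum_ym^U_{xy}=0$.

We say that $U$ is an \emph{approximate half-plane} with unit normal $n$ and width $w$ if
\[
\{x:\langle x,n\rangle>w\}\subseteq U\subseteq\{x:\langle x,n\rangle>-w\},
\]
where $x$ ranges over $\bbZ^2$. Since also $m^U_{xy}=-\sum_{z\notin U}\mu_{zxy}$, the current of such a set is concentrated near its boundary:
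\begin{equation}\label{eq:mdecay}
|m^U_{xy}|\le f(|x-y|)\,f(|\langle x,n\rangle|).
\end{equation}
If $U$ and $V$ are approximate half-planes with linearly independent normals, the flux
\[
\beta(U,V)\coloneqq\sum_{x\in V,\ y\notin V}m^U_{xy}
\]
therefore converges absolutely.

\begin{defn}
The \emph{Hall conductance} of $\omega$ is $\sigma\coloneqq\beta(\{x_2>0\},\{x_1>0\})$.
\end{defn}

\begin{rem}
Let $K_U$ be the formal sum of the $k_{xy}$ with $x\in U$ and $y\notin U$. Since the dressed charges drop out of expectations of commutators, $\beta(U,V)=i\omega([K_U,K_V])$. Up to a sign convention, this is the expression for the Hall conductance in \cite{BBDF,KS}. It does not depend on the choice of the $k_{xy}$, and it is constant on charge-conserving gapped phases \cite{KS}. For a Chern insulator such as the Haldane model \cite{Hal}, $2\pi\sigma$ is the Chern number up to sign. In particular, phases with $\sigma\neq0$ exist.
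\end{rem}

\begin{lem}\label{lem:flux}
If the normals of $V$ and $U$, in this order, form a positively oriented basis, then $\beta(U,V)=\sigma$.
\end{lem}

\begin{proof}
Let $(U,V)$ and $(U,V')$ be two such pairs, and put $g\coloneqq1_V-1_{V'}$. Apart from a bounded set, $g$ vanishes on a double cone around the boundary line of $U$. By \eqref{eq:mdecay}, $\sum_{x,y}|g(x)m^U_{xy}|<\infty$. Hence
\[
\beta(U,V)-\beta(U,V')=\tfrac12\sum_{x,y}(g(x)-g(y))m^U_{xy}=\sum_xg(x)\sum_ym^U_{xy}=0 .
\]
Next let $(U,V)$ and $(U',V)$ be two such pairs, and put $g\coloneqq1_U-1_{U'}$. Now $g$ vanishes on a double cone around the boundary line of $V$, apart from a bounded set. Thus
\[
\beta(U,V)-\beta(U',V)=\sum_zg(z)\sum_{x\in V,\ y\notin V}\mu_{zxy},
\]
with absolute convergence. For fixed $z$, antisymmetry lets us extend the inner sum to all $y$, so it vanishes by \eqref{eq:mu}. Finally, we can pass from any positively oriented pair to the standard one by changing $U$ and $V$ alternately, rotating their normals in small steps.
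\end{proof}

\section{Edge operators}\label{sec:edge}

We fix a width $w\ge1$, a smooth profile $\varphi\colon\bbR\to\bbC$ supported in $[-1,1]$, and a smooth real cutoff $\chi$ that is supported in $[-1,1]$ and equals $1$ on $[-\frac12,\frac12]$.

\begin{defn}\label{def:edge}
Let $L\ge1$ and $c\in\bbR^2$. A region $\Lambda\subseteq\bbZ^2$ has an \emph{edge of length $L$ at $c$} if there are positively oriented Cartesian coordinates $(s,u)$ centered at $c$ and a set $U\subseteq\bbZ^2$ such that
\[
\{u>w\}\subseteq U\subseteq\{u>-w\},\qquad\Lambda\cap B_{10L}(c)=U\cap B_{10L}(c).
\]
\end{defn}

Half-planes, and cones of any opening angle in $(0,2\pi)$, have arbitrarily long edges. A square has an edge whose length is proportional to its side. Note that the bound \eqref{eq:mdecay} holds for $U$, with $\langle x,n\rangle$ replaced by $u(x)$, uniformly in $c$.

Fix such an edge for the rest of this section. Put
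\[
F(x)\coloneqq\varphi\bigl(s(x)/L\bigr)\,\chi\bigl(u(x)/L\bigr).
\]
Then $F$ is supported in the box $D\coloneqq\{|s|\le L,\ |u|\le L\}$, and $|F(x)-F(y)|\le C|x-y|/L$. Let $\bar Q(F)\coloneqq\sum_xF(x)\bar q_x$. Both this operator and its adjoint have $\Omega$ as an eigenvector. We cut it into two parts by defining
\begin{equation}\label{eq:Z}
Z\coloneqq\Pi_\Lambda\bar Q(F)-\omega\bigl(\Pi_\Lambda\bar Q(F)\bigr),\qquad
Z'\coloneqq\Pi_{\Lambda^c}\bar Q(F)-\omega\bigl(\Pi_{\Lambda^c}\bar Q(F)\bigr).
\end{equation}
These operators are neutral, $Z\in\fA(\Lambda)$, and $Z'\in\fA(\Lambda^c)$. In particular $Z'\in\cR_\Lambda'$. Replacing $\varphi$ by $\overline\varphi$ replaces them by their adjoints. Since $D$ contains $O(L^2)$ sites,
\begin{equation}\label{eq:Zlocal}
\|Z\|\le CL^2,\qquad\|Z-\Pi_{B_{2L+r}(c)}Z\|\le L^2f(r),
\end{equation}
and the same bounds hold for $Z'$.

The goal of this section is the following proposition. Its last part is a lattice form of the commutation relation of the edge current algebra \cite{Wen}.

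\begin{prop}\label{prop:edge}
The operators $Z$ and $Z'$ satisfy
\begin{enumerate}
\item $\|Z\Omega\|^2+\|Z^*\Omega\|^2\le CL$,
\item $\|(Z+Z')\Omega\|^2+\|(Z+Z')^*\Omega\|^2\le C/L$,
\item $\bigl|\omega([Z^*,Z])-\sigma\kappa(\varphi)\bigr|\le C/L$.
\end{enumerate}
\end{prop}

We first estimate sums of operators that live near the edge. Let $d(x)$ be the distance from $x$ to $\Lambda^c$ if $x\in\Lambda$, and to $\Lambda$ otherwise. We say that an almost local family $(b_x)$ is \emph{concentrated on the edge} if
\[
\dist(b_x,\bbC1)\le f(d(x))\qquad\text{and}\qquad\|b_x\|\le f(\dist(x,D)).
\]

\begin{lem}\label{lem:sums}
Let $(b_x)$ be concentrated on the edge, and let $b\coloneqq\sum_xb_x$. Then $\|(b-\omega(b))\Omega\|^2\le CL$. Moreover, for every almost local family $(a_y)$,
\[
\sum_{x,y}(1+|x-y|)\,\|[a_y,b_x]\|\le CL .
\]
\end{lem}

\begin{proof}
Let $\delta(x)$ be the distance from $x$ to the segment $\{|s|\le L,\ u=0\}$. For a site $y\in D$, we have $\delta(y)=|u(y)|\le d(y)+w$ by Definition \ref{def:edge}. Also $d(y)\le d(x)+|x-y|$ for every $x$. Taking $y$ to be a site of $D$ nearest to $x$, we get
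\[
\delta(x)\le d(x)+2\dist(x,D)+C .
\]
Hence $\dist(b_x,\bbC1)\le f(\delta(x))$. Covariances and commutators are unchanged when a scalar is added to $b_x$. By \eqref{eq:cluster} and almost locality, both $|\omega(b_x^*b_y)-\omega(b_x^*)\omega(b_y)|$ and $\|[a_y,b_x]\|$ are therefore at most $f(|x-y|)f(\delta(x))$. The claims follow because $\sum_xf(\delta(x))\le CL$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:edge}]
In (1) and (2) it suffices to bound the first term, since we may replace $\varphi$ by $\overline\varphi$.

(1) Put $b_x\coloneqq F(x)\bigl(\Pi_\Lambda\bar q_x-1_\Lambda(x)\bar q_x\bigr)$. If $x\in\Lambda$, then $\Pi_\Lambda$ fixes every operator supported at distance less than $d(x)$ from $x$. If $x\notin\Lambda$, it maps every such operator to a scalar. Hence $(b_x)$ is concentrated on the edge. The operator $Z-\sum_xb_x$ is a combination of dressed charges and the identity, so it has $\Omega$ as an eigenvector. Since $\omega(Z)=0$, Lemma \ref{lem:sums} gives $\|Z\Omega\|^2\le CL$.

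(2) By antisymmetry of $k_{xy}$,
\[
\bar Q(F)=\sum_xF(x)q_x-\sum_xk_x,\qquad k_x\coloneqq\tfrac12\sum_y(F(x)-F(y))k_{xy}.
\]
The family $(Lk_x)$ is almost local, and $\|Lk_x\|\le f(\dist(x,D))$. Consider the map
\[
T\coloneqq(1-\Pi_\Lambda)(1-\Pi_{\Lambda^c})=1-\Pi_\Lambda-\Pi_{\Lambda^c}+\tr .
\]
It annihilates $\fA(\Lambda)$ and $\fA(\Lambda^c)$, and in particular every $q_x$. Put $r_x\coloneqq Tk_x$ and $R\coloneqq\sum_xr_x$. Then $(Lr_x)$ is concentrated on the edge, and $T\bar Q(F)=-R$. The last equation says that
\begin{equation}\label{eq:split}
Z+Z'\in\bar Q(F)+R+\bbC1 .
\end{equation}
Since $\omega(Z+Z')=0$, it follows that $(Z+Z')\Omega=(R-\omega(R))\Omega$. By Lemma \ref{lem:sums}, the squared norm of this vector is at most $CL\cdot L^{-2}$.

(3) The operator $Z'$ commutes with $Z^*$, and $\omega([Z^*,\bar Q(F)])=0$. So \eqref{eq:split} gives
\[
\omega([Z^*,Z])=\omega([Z^*,R]).
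\]
Up to a scalar, $Z^*$ equals $\sum_{z\in\Lambda}\overline{F(z)}q_z-\sum_y\Pi_\Lambda k_y^*$. By Lemma \ref{lem:sums},
\[
\sum_{x,y}\|[\Pi_\Lambda k_y^*,r_x]\|\le\frac CL,\qquad
\sum_{x,z}|F(z)-F(x)|\,\|[q_z,r_x]\|\le\frac CL .
\]
Therefore
\[
\omega([Z^*,Z])=\sum_x\overline{F(x)}\,\omega([Q_\Lambda,r_x])+O(1/L).
\]
Since $k_{xy}$ is neutral, we have $[Q_\Lambda,\Pi_\Lambda k_{xy}]=[Q,\Pi_\Lambda k_{xy}]=0$. Also $[Q_\Lambda,\Pi_{\Lambda^c}k_{xy}]=0$ by locality. Thus $[Q_\Lambda,Tk_{xy}]=[Q_\Lambda,k_{xy}]$, and we arrive at
\begin{equation}\label{eq:comm}
\omega([Z^*,Z])=-\frac i2\sum_{x,y}\overline{F(x)}\,(F(x)-F(y))\,m^\Lambda_{xy}+O(1/L).
\end{equation}

We make two replacements in this sum, each of which changes it by at most $f(L)$. First we replace $m^\Lambda$ by $m^U$. This is allowed because $x\in D$, while $\Lambda$ and $U$ agree on $B_{10L}(c)$. Then we drop the cutoff $\chi$ from $F$. This affects only terms with $|s(x)|\le L$ in which $|u(x)|\ge L/4$ or $|x-y|\ge L/4$, and these are controlled by \eqref{eq:mdecay}.

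Write $t_x\coloneqq s(x)/L$, and let $h$ be a primitive of $\overline\varphi\varphi'$. Then
\[
\overline{\varphi(t_x)}\bigl(\varphi(t_x)-\varphi(t_y)\bigr)-\bigl(h(t_x)-h(t_y)\bigr)
=\int_{t_y}^{t_x}\bigl(\overline{\varphi(t_x)}-\overline{\varphi(t)}\bigr)\varphi'(t)\,dt .
\]
The right side is at most $C|x-y|^2/L^2$ in absolute value, and it vanishes unless $|x-y|\ge|s(x)|-L$. By \eqref{eq:mdecay}, its total contribution to \eqref{eq:comm} is $O(1/L)$. Finally, let $V_t\coloneqq\{s>Lt\}$. Then $h(t_x)-h(t_y)=\int h'(t)\bigl(1_{V_t}(x)-1_{V_t}(y)\bigr)dt$, so Lemma \ref{lem:flux} gives
\[
-\frac i2\sum_{x,y}\bigl(h(t_x)-h(t_y)\bigr)m^U_{xy}=-i\int h'(t)\,\beta(U,V_t)\,dt=\sigma\kappa(\varphi).\qedhere
\]
\end{proof}

\section{The modular spectrum along an edge}\label{sec:spectrum}

We now apply \S\ref{sec:modular} with $\cM=\cR_\Lambda$ and $\Psi=\Omega$.

\begin{proof}[Proof of Theorem \ref{thm:B}]
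The three displayed estimates follow from Proposition \ref{prop:edge} and Lemma \ref{lem:mirror}, with $\eta^2=C/L$. Suppose $\theta\coloneqq\sigma\kappa(\varphi)>0$; the other sign is symmetric. Write $y\coloneqq\tanh(E/2)$. For $0<a_0<b_0$, the first two estimates give
\[
\int_{0<y<a_0/L}y\,d\nu_Z\le Ca_0,\qquad
\int_{y>b_0/L}y\,d\nu_Z\le\frac L{b_0}\int y^2\,d\nu_Z\le\frac C{b_0}.
\]
Choose $a_0$ and $b_0$ so that both bounds are at most $\theta/8$. For large $L$, the third estimate gives $\int_{y>0}y\,d\nu_Z\ge\theta/2$. Hence the integral of $y$ over $\{a_0/L\le y\le b_0/L\}$ is at least $\theta/4$, and this set has measure at least $\theta L/(4b_0)$. For large $L$, it is contained in $\{2a_0/L\le E\le4b_0/L\}$.
\end{proof}

\begin{rem}
The sum rule becomes exact in the scaling limit. Let $\tilde\nu_L$ be the image of $L^{-1}\nu_Z$ under $E\mapsto LE$. These measures have bounded mass, and the functions $L\tanh(\cdot/2L)$ are bounded in $L^2(\tilde\nu_L)$. So the measures are tight as $L\to\infty$, and the functions are uniformly integrable. Every weak limit point therefore has a finite second moment and has first moment exactly $2\sigma\kappa(\varphi)$.
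\end{rem}

\section{Cone algebras}\label{sec:cones}

Theorem \ref{thm:B} concerns the modular operator of one state, whereas the type depends on all normal states. As in \cite{KMSW,Naa11,Wal}, we compare them by moving the operators to infinity along the boundary. A similar use of asymptotic commutativity to control modular spectra appears in \cite{Sto}. We do not need a translation symmetry, because Proposition \ref{prop:edge} is uniform in the position of the edge.

\begin{lem}\label{lem:infinity}
Let $(Y_n)$ be a bounded sequence in $\fA$ such that $\|[Y_n,A]\|\to0$ for all $A\in\fA$. Then $\langle\Psi,(Y_n\otimes1)\Psi\rangle-\omega(Y_n)\to0$ for every unit vector $\Psi\in\cH\otimes\ell^2$.
\end{lem}

\begin{proof}
Every weak limit point of $Y_n-\omega(Y_n)$ commutes with $\fA$, so it is a scalar by purity. Its expectation in $\Omega$ is zero. Hence the sequence tends to zero weakly. Since it is bounded, it also tends to zero $\sigma$-weakly.
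\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
By Lemma \ref{lem:factor}, $\cR_\Lambda$ is a factor. It acts on a separable space and is generated by an increasing sequence of matrix algebras. By the uniqueness of the hyperfinite factor of type $\III_1$ \cite{Haa}, only the type remains to be determined.

Suppose that $\cR_\Lambda$ is not of type $\III_1$. By Theorem \ref{thm:connes}, there are a normal state on $\cR_\Lambda$ and a number $g>0$ such that the spectrum of $-\log\Delta$ for this state meets $(-g,g)$ only at $0$. The state is induced by a unit vector $\Psi\in\cH\otimes\ell^2$. We apply \S\ref{sec:modular} to $\cR_\Lambda\otimes1$ and $\Psi$. For every $Z\in\cR_\Lambda$, the gap gives
\begin{equation}\label{eq:gap}
\Bigl|\int\tanh\tfrac E2\,d\nu_Z\Bigr|\le\frac1{\tanh(g/2)}\int\tanh^2\!\tfrac E2\,d\nu_Z .
\end{equation}

Choose $\varphi$ with $\kappa(\varphi)=1$, and fix $L$. An edge of length $L'>L$ at $c$ gives an edge of length $L$ at every point of its central line within distance $10(L'-L)$ of $c$. Since $\Lambda$ has arbitrarily long edges, it has edges of length $L$ at points $c_n\to\infty$. Let $Z_n$ and $Z_n'$ be the corresponding operators \eqref{eq:Z}. They are even, so by \eqref{eq:Zlocal} they form bounded sequences that asymptotically commute with $\fA$. The same is true of their adjoints and products. By Lemma \ref{lem:infinity}, parts (2) and (3) of Proposition \ref{prop:edge} therefore hold for large $n$ with $\Psi$ in place of $\Omega$ and $2C$ in place of $C$. Lemma \ref{lem:mirror} and \eqref{eq:gap} now give
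\[
|\sigma|\le\frac CL\Bigl(1+\frac1{\tanh(g/2)}\Bigr).
\]
Neither $C$ nor $g$ depends on $L$. Letting $L\to\infty$ gives $\sigma=0$, a contradiction.
\end{proof}

\begin{rem}
By \cite{vLSWW}, it follows that every unit vector in $\cH$ is embezzling for the bipartite system $(\cR_\Lambda,\cR_\Lambda')$. For a spin system satisfying Haag duality, the second algebra is $\cR_{\Lambda^c}$. Haag duality can fail for ground states \cite{WW}, and we have not used it. The hypothesis $\sigma\neq0$ cannot be dropped: product states and the toric code, with all charges set to zero, are admissible and have cone algebras of types $\mathrm I_\infty$ and $\mathrm{II}_\infty$.
\end{rem}

\section{Finite regions}\label{sec:finite}

In this section $\sigma\ne0$, and $\Lambda$ is a finite region with an edge of length $N$. Then $\fA(\Lambda)$ is a matrix algebra, so $\cH=\cH_\Lambda\otimes\cH'$ with $\fA(\Lambda)=B(\cH_\Lambda)\otimes1$. By Lemma \ref{lem:factor}, $\rho$ commutes with the charge $Q_\Lambda$. We may therefore choose a Schmidt decomposition
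\[
\Om{}\Omega=\sum_a\sqrt{\lambda_a}\,e_a\otimes e'_a,\qquad\lambda_a=e^{-\varepsilon_a}>0,\qquad Q_\Lambda e_a=n_ae_a .
\]
The main step is to show that the distribution of the entanglement energy is almost invariant under shifts, in all charge sectors at once.

\begin{prop}\label{prop:shift}
For each $n\in\bbZ$, let $G_n\colon\bbR\to\bbR$ be a $C^3$ function such that $G_n$ and its first three derivatives are bounded by $1$. Then
\[
\Bigl|\sum_a\lambda_a\,G_{n_a}'(\varepsilon_a)\Bigr|\le CN^{-1/11}.
\]
\end{prop}

\begin{proof}
Put $g_a\coloneqq G'_{n_a}(\varepsilon_a)$ and $\psi_a\coloneqq(G_{n_a}-G_{n_a}')(\varepsilon_a)$, and define
\[
\Omega_g\coloneqq\sum_ag_a\sqrt{\lambda_a}\,e_a\otimes e_a',\qquad
\Omega_\psi\coloneqq\sum_a\psi_a\sqrt{\lambda_a}\,e_a\otimes e_a' .
\]
These vectors have norm at most $2$. Choose $\varphi$ with $\kappa(\varphi)=1$. Let $Z,Z'$ be the operators \eqref{eq:Z} for any edge of $\Lambda$ of length $L$, and put
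\[
X\coloneqq Z^*Z'-ZZ'^* .
\]
Since $Z$ commutes with $Z'$ and $Z'^*$, we have $X^*=-X$. We claim that
\begin{equation}\label{eq:claim}
\langle\Omega_g,[Z^*,Z]\Omega\rangle=\operatorname{Re}\langle\Omega_\psi,X\Omega\rangle+O(1/L).
\end{equation}

The operator $Z'$ acts on $\cH'$. Write $Z_{ba}\coloneqq\langle e_b,Ze_a\rangle$ and $Y_{ba}\coloneqq-\langle e_a',Z'e_b'\rangle$, and put $t_{ba}\coloneqq\tanh((\varepsilon_b-\varepsilon_a)/2)$. Taking components in Proposition \ref{prop:edge}(2) gives
\[
\sum_{a,b}\bigl|Z_{ba}\sqrt{\lambda_a}-Y_{ba}\sqrt{\lambda_b}\bigr|^2\le\frac CL,\qquad
\sum_{a,b}\bigl|Z_{ba}\sqrt{\lambda_b}-Y_{ba}\sqrt{\lambda_a}\bigr|^2\le\frac CL .
\]
The sum of the two expressions inside the absolute values is $(Z_{ba}-Y_{ba})(\sqrt{\lambda_a}+\sqrt{\lambda_b})$. Together with Theorem \ref{thm:B} and Example \ref{ex:matrix}, this yields
\begin{equation}\label{eq:two}
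\sum_{a,b}(\lambda_a+\lambda_b)|Z_{ba}-Y_{ba}|^2\le\frac CL,\qquad
\sum_{a,b}(\lambda_a+\lambda_b)|Z_{ba}|^2t_{ba}^2\le\frac CL .
\end{equation}
Expanding in the Schmidt basis, we find
\begin{align}
\langle\Omega_g,[Z^*,Z]\Omega\rangle&=\sum_{a,b}|Z_{ba}|^2(\lambda_ag_a-\lambda_bg_b)+O(1/L),\label{eq:first}\\
\operatorname{Re}\langle\Omega_\psi,X\Omega\rangle&=\sum_{a,b}\sqrt{\lambda_a\lambda_b}\,\operatorname{Re}(\overline{Z_{ba}}Y_{ba})\,(\psi_b-\psi_a).\label{eq:second}
\end{align}
The error in \eqref{eq:first} comes from the kernel of $\rho$. It is at most $\|(1-P)Z\Omega\|^2+\|(1-P)Z^*\Omega\|^2$, which is $O(1/L)$ by Lemma \ref{lem:mirror}.

Since $Z$ is neutral, only pairs with $n_a=n_b$ contribute to these sums. For such pairs $|\psi_b-\psi_a|\le C|t_{ba}|$. By \eqref{eq:two} and the Cauchy--Schwarz inequality, we may replace $Y_{ba}$ by $Z_{ba}$ in \eqref{eq:second} at a cost of $O(1/L)$. For the same pairs we also have
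\[
\bigl|(\lambda_ag_a-\lambda_bg_b)-\sqrt{\lambda_a\lambda_b}\,(\psi_b-\psi_a)\bigr|\le C(\lambda_a+\lambda_b)\,t_{ba}^2 .
\]
Indeed, let $E\coloneqq\varepsilon_b-\varepsilon_a$. For $|E|>1$ the inequality is trivial. For $|E|\le1$, Taylor's theorem shows that both terms on the left equal $\lambda_aE\,(G'_{n_a}-G''_{n_a})(\varepsilon_a)+O(\lambda_aE^2)$. One more use of \eqref{eq:two} proves \eqref{eq:claim}.

We now average \eqref{eq:claim} over many edges. Let $L\le N/2$. Along the given edge of length $N$ there are $m\ge N/(4L)$ edges of length $L$ whose centers are spaced $20L$ apart. Let $Z_j$ and $X_j$ be the corresponding operators, and let $A_j$ stand for either $[Z_j^*,Z_j]$ or $X_j$. By \eqref{eq:Zlocal} and Definition \ref{def:admissible}(1),
\[
|\omega(A_j^*A_l)-\omega(A_j^*)\omega(A_l)|\le CL^8(1+|j-l|)^{-2}.
\]
It follows that
\[
\Bigl\|\frac1m\sum_j\bigl(A_j-\omega(A_j)\bigr)\Omega\Bigr\|\le\frac{CL^4}{\sqrt m}.
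\]
In the averaged form of \eqref{eq:claim}, we may thus replace each operator by its expectation, with an error $O(L^4/\sqrt m)$. On the right, $\omega(X_j)$ is imaginary and $\langle\Omega_\psi,\Omega\rangle$ is real, so nothing remains. On the left, $\omega([Z_j^*,Z_j])=\sigma+O(1/L)$ by Proposition \ref{prop:edge}(3). Hence
\[
|\sigma|\,|\langle\Omega_g,\Omega\rangle|\le C\bigl(L^{-1}+L^{9/2}N^{-1/2}\bigr).
\]
For large $N$, we take $L=N^{1/11}$ and use $\langle\Omega_g,\Omega\rangle=\sum_a\lambda_ag_a$. For bounded $N$, the statement is trivial.
\end{proof}

The passage from shift invariance to embezzlement follows the analysis of spectral distribution functions in \cite{vLSWW}. We carry it out separately in each charge sector, so that the unitaries conserve charge.

\begin{proof}[Proof of Theorem \ref{thm:C}]
For (1), apply Proposition \ref{prop:shift} to suitable multiples of $t^{-1}\sin(t\varepsilon)$ and $t^{-1}\cos(t\varepsilon)$. These functions of $\varepsilon$ and their first three derivatives are bounded by $C(|t|^{-1}+t^2)$.

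For (2), put $\eta\coloneqq(SN^{-1/11})^{1/3}$. We may assume that $0<\eta\le1$, since the other cases are trivial. Let $e^{-s_i}$ be the nonzero squared Schmidt coefficients of $\Xi$, so that $S=\sum_ie^{-s_i}s_i$. Let $\zeta(y)\coloneqq e^{-y}1_{y>0}$, and define
\[
D_n(y)\coloneqq\sum_{a:\,n_a=n}\lambda_a\,\zeta(y-\varepsilon_a)=e^{-y}\,\#\{a:n_a=n,\ \lambda_a>e^{-y}\}.
\]
The corresponding function for $\Omega\otimes\Xi$ is $\sum_ie^{-s_i}D_n(\cdot-s_i)$. The $\ell^1$ distance between two decreasingly ordered lists of nonnegative numbers equals the $L^1$ distance between their counting functions. Order the squared Schmidt coefficients of $\Omega\otimes|00\rangle$ and $\Omega\otimes\Xi$ within each charge sector. Their total $\ell^1$ distance is then at most
\begin{equation}\label{eq:l1}
\sum_ie^{-s_i}\sum_n\|D_n-D_n(\cdot-s_i)\|_{1}.
\end{equation}

The function $\zeta$ has bounded variation. Mollifying it at scale $\eta$ gives a smooth $\zeta_\eta$ with $\|\zeta-\zeta_\eta\|_1\le C\eta$ and $\|\zeta_\eta^{(j)}\|_1\le C\eta^{-2}$ for $0\le j\le3$. For measurable functions $v_n\colon\bbR\to[-1,1]$, put $G_n(\varepsilon)\coloneqq\int v_n(y)\zeta_\eta(y-\varepsilon)\,dy$. By duality, for $s\ge0$,
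\[
\sum_n\|D_n-D_n(\cdot-s)\|_1\le C\eta+\sup_{(v_n)}\Bigl|\int_0^s\sum_a\lambda_aG'_{n_a}(\varepsilon_a+r)\,dr\Bigr|
\le C\eta+Cs\,\eta^{-2}N^{-1/11}.
\]
In the last step we applied Proposition \ref{prop:shift} to the translates of the $G_n$. Hence \eqref{eq:l1} is at most $C\eta+CS\eta^{-2}N^{-1/11}\le C\eta$.

The gauge action is implemented on $\cH$ by unitaries that fix $\Omega$. They factor as $e^{i\theta Q_\Lambda}\otimes e^{i\theta Q'}$, where $Q'$ acts on $\cH'$. The component of $\Omega$ with $Q_\Lambda=n$ has $Q'=-n$. For each $n$, choose unitaries on $\{Q_\Lambda=n\}\otimes\bbC^d$ and $\{Q'=-n\}\otimes\bbC^d$ that match the ordered Schmidt bases of $\Omega\otimes|00\rangle$ and $\Omega\otimes\Xi$ in that sector. Let $W$ and $W'$ be their direct sums, extended by the identity on the remaining sectors. Both conserve charge. Since $\Lambda$ is finite, the neutral elements of $\fA(\Lambda)'$ belong to $\cR_{\Lambda^c}$, for fermions as well as for spins. Thus $W'\in\cR_{\Lambda^c}\otimes M_d$. Finally, $(\sqrt\lambda-\sqrt{\lambda'})^2\le|\lambda-\lambda'|$ for $\lambda,\lambda'\ge0$, so
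\[
\bigl\|WW'(\Omega\otimes|00\rangle)-\Omega\otimes\Xi\bigr\|^2\le C\eta .\qedhere
\]
\end{proof}

\end{document}
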